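# Directed percolation with cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let the directed edges $[x,x+s\rangle$ of $\mathbb Z^d$, with $s$ in a finite set, be open independently with probabilities $p_s<1$. No symmetry is assumed, and directed cycles are allowed. We prove that the percolation probability is a continuous function of the $p_s$, so that no such model percolates at criticality. We show also that a percolating model percolates near a plane, and that two infinite forward clusters have a common vertex which is joined to infinity. The proofs rest on a new gluing inequality, valid on every directed graph.

## 1. Introduction

Broadbent and Hammersley [6] defined percolation on lattices whose edges may be passable in one direction only. The absence of an infinite open path at the critical point is now known for two opposite kinds of lattice.

In the first kind, every edge points forwards in 'time'. Here the theorem is due to Bezuidenhout and Grimmett [4], and Bezuidenhout and Gray [3] removed the assumption of symmetry. Grimmett and Hiemer [12] developed the block construction for such lattices, and deduced a uniqueness theorem which answered a question of Benjamini.

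In the second kind, the edges are undirected. Kozma and Nitzan [15] reduced this case to the inequality
$$\mathbb P(o\to b)\ge \mathbb P(o\to A)\min_{a\in A}\mathbb P(a\to b),\tag{1.1}$$
and the problem was settled in 2026; see [1, 19, 20], and [5, 9, 14] for further accounts and proofs.

Most directed models are of neither kind. Examples include the resistor–diode networks of Redner [21] and the randomly oriented lattices of Grimmett [11]. Neither method applies to them as it stands. A path may return to a region already examined, so the independence used in [3, 4, 12] is lost, and (1.1) is false for directed graphs. To our knowledge, the problem has been open even for the nearest-neighbour model on $\mathbb Z^3$ with unequal positive probabilities in opposite directions.

We solve it for all translation-invariant bond models of finite range. Sections 2 and 3 contain the notation and results. In Section 4 we prove a substitute for (1.1) which holds on every directed graph, and in Section 5 we put it in a form suited to lattices. Section 6 finds coordinates in which open paths can be steered. The block construction follows in Section 7, and uniqueness in Section 8. We use neither (1.1) nor the results of [3, 4], so both known cases on $\mathbb Z^d$ receive a common proof.

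Some of the ideas are borrowed. The plan of passing from a gluing inequality to a block construction, in which conditional probabilities are tested at many successive layers, is that of [15]. Blocks adapted to an asymmetric model appear in [3, 17], and our way of choosing them resembles Forster's isotropic position [8]. The correlation inequality of van den Berg, Häggström and Kahn [2] is the main input to Section 4.

## 2. Notation

Let $S$ be a finite subset of $\mathbb Z^d\setminus\{0\}$, and let $\mathbf p=(p_s)\in[0,1)^S$. Under $\mathbb P_{\mathbf p}$, each edge $[x,x+s\rangle$ is open with probability $p_s$, independently of all others. The *tail* of this edge is $x$, and the edges *at* a set are those whose tails lie in it.

We write $o\to Z$ in $W$ if some open directed path, possibly of length zero, joins $o$ to a vertex of $Z$ and has all its vertices in $W$. Let $C_o=\{x:o\to x\}$. We write $o\to\infty$ if $C_o$ is infinite, and set $\theta(\mathbf p)=\mathbb P_{\mathbf p}(0\to\infty)$.

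The Euclidean and operator norms are $|\cdot|$ and $\|\cdot\|$. Let $R=\max_{s\in S}|s|$ and $B(r)=[-r,r]^d\cap\mathbb Z^d$. If $\xi$ is a configuration of the edges at $B(r)$, then $\mathbb P^\xi$ is the product measure obtained by conditioning on $\xi$.

We use the Harris inequality and Lévy's zero–one law. We use also Bessel's inequality: for independent non-trivial events $E_j$ and any event $F$,
$$\sum_j \frac{\operatorname{cov}(1_F,1_{E_j})^2}{\operatorname{var}(1_{E_j})}\le \mathbb P(F).\tag{2.1}$$
In particular, for an increasing event $F$,
$$\sum_e p_e(1-p_e)\,\mathbb P(e\text{ is pivotal for }F)^2\le1.\tag{2.2}$$

## 3. Principal results

**Theorem 1.** *For every $d$ and $S$, the function $\theta$ is continuous on $[0,1)^S$. In particular, $\theta(\mathbf p)=0$ at every critical point, that is, at every point of the boundary of $\{\theta>0\}$ in $[0,1)^S$.*

The law of $C_0$ does not depend on how $[x,y\rangle$ is coupled with $[y,x\rangle$, since an exploration of $C_0$ need examine at most one of them (cf. [18]). Theorem 1 therefore applies to resistor–diode networks and randomly oriented lattices. When $p_s=p_{-s}$, it is the statement for undirected percolation.

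The next result extends the uniqueness theorem of [12], and gives a directed form of the slab theorem of [13].

**Theorem 2.** *Suppose that $\theta(\mathbf p)>0$ and that $\{s:p_s>0\}$ generates the group $\mathbb Z^d$.*

(a) *Almost surely, whenever $x\to\infty$ and $x'\to\infty$, there exists $z$ such that $x\to z$, $x'\to z$ and $z\to\infty$.*

(b) *There exist a two-dimensional subspace $\Pi$ of $\mathbb R^d$ and $k<\infty$ such that, with positive probability, $0\to\infty$ within distance $k$ of $\Pi$.*

Both theorems depend on the following inequality.

**Theorem 3.** *Let the edges of a countable directed graph be open independently, with arbitrary probabilities. Let $o$ be a vertex, and let $A$, $Z$ be sets of vertices with $A$ finite. If $\mathbb P(o\not\to A)\le e^{-g}$ where $g>0$, then*
$$\min_{a\in A}\mathbb P(a\to Z,\ o\not\to Z)\le 12\,g^{-1/3}.$$
*In particular, $\mathbb P(o\to Z)\ge\min_{a\in A}\mathbb P(a\to Z)-12g^{-1/3}$.*

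The error cannot be smaller than order $1/g$. Let $|A|=n$ and $Z=\{b\}$, and for $a\in A$ give the edges $[o,a\rangle$, $[a,b\rangle$, $[a,o\rangle$ the probabilities $g/n$, $1/g$, $1$. As $n\to\infty$,
$$\mathbb P(o\not\to A)\to e^{-g},\qquad \mathbb P(o\not\to b)\to e^{-1},\qquad \mathbb P(a\not\to b)\to(1-1/g)e^{-1}.$$
For large $g$, this example also violates (1.1).

We do not treat the other two subjects of [12], namely transience and infinite range.

## 4. Proof of Theorem 3

We use the following theorem ([2], Theorem 1.3 and Section 3).

> **(BHK)** In a finite directed graph with independent edges, let $X$ be a set of vertices with $\mathbb P(o\not\to X)>0$. Conditional on $o\not\to X$, any two increasing functions of $C_o$ are non-negatively correlated.

We may assume that $g\ge1$ and that $\mathbb P(o\not\to A)<e^{-g}$. By approximation, we may take the graph to be finite, with probabilities in $(0,1)$. Replacing each edge by several parallel edges, we may take these probabilities to be at most $\frac14$.

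For each $a\in A$, add a vertex $a^*$ and an edge $[a,a^*\rangle$, and write $X^*=\{a^*:a\in X\}$. Give the new edges a probability less than $1$, but so close to $1$ that $\mathbb P(o\not\to A^*)\le e^{-g}$. Their only purpose is to keep the logarithms below finite.

Explore $C_o$ by examining, at each step, an unexamined original edge whose tail is known to lie in $C_o$. Stop when there is no such edge. Given the current information $\mathcal F$, define, for $X\subseteq A$ and $a\in A$,
$$\Gamma(X)=-\log\mathbb P(o\not\to X^*\mid\mathcal F),$$
$$Y(a)=\mathbb P(o\not\to Z,\ a\not\to Z\mid\mathcal F),\qquad M=\mathbb P(o\not\to Z\mid\mathcal F).$$
Let $e$ be the next edge to be examined, and let $p$ be its probability. Superscripts $0$ and $1$ denote values after $e$ is found to be closed or open.

**Lemma 4.1.**

(a) *The functions $\Gamma^0,\Gamma^1$ are non-decreasing and submodular, and vanish at $\varnothing$.*

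(b) *There is a non-decreasing function $h:2^A\to[0,1)$ with $h(\varnothing)=0$ such that*
$$\Gamma=\Gamma^0-\log(1-ph),\qquad \Gamma^1=\Gamma^0-\log(1-h).$$

(c) *We have $Y^0=Y+pc$ and $Y^1=Y-(1-p)c$, where $0\le c(a)\le w:=M^0-M^1$.*

*Proof.* All the conditional measures are product measures. By (BHK), the events $o\not\to X_1^*$ and $o\not\to X_2^*$ are non-negatively correlated given $o\not\to(X_1\cap X_2)^*$. This is submodularity, and the rest of (a) is clear.

Let $h=1-\exp(\Gamma^0-\Gamma^1)$. The two identities in (b) follow, and
$$\mathbb P(e\text{ open}\mid\mathcal F,\ o\not\to X^*)=\frac{p(1-h(X))}{1-ph(X)}.$$
Subdivide $e$ by a vertex, making the second half surely open. Then $e$ is open exactly when this vertex lies in $C_o$. By (BHK), the displayed probability is non-increasing in $X$, so $h$ is non-decreasing.

Finally, $c(a)=Y^0(a)-Y^1(a)$ is the conditional probability that $e$ is pivotal for $\{o\to Z\}\cup\{a\to Z\}$. Since the tail of $e$ lies in $C_o$, the edge is then pivotal for $\{o\to Z\}$. This proves (c). $\square$

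We follow a smoothed minimum of $Y$ over the part of $A$ which is likely to be reached. Let $\kappa=288g^{1/3}$ and $f(x)=\max\{x,0\}^3/(3\kappa)$. For a function $u$ on the subsets of $A$, let
$$I_u(z)=\int_0^z u\big(\{a:Y(a)\le y\}\big)\,f'(z-y)\,dy,$$
and define
$$V=\sup_{z\ge0}\{z-I_\Gamma(z)\}.$$
If $m$ is a measure on $A$, then $I_m(z)=\sum_a m(a)f(z-Y(a))$.

Examining $e$ shifts the minimum towards vertices favoured by the outcome, at a cost of order $wh$. It also increases $\Gamma$ on average, by order $h^2$. The next lemma balances the two effects.

**Lemma 4.2.** *If $V\le1$, then $(1-p)V^0+pV^1\le V+48\,p(1-p)w^2/\kappa$.*

*Proof.* List $A$ as $a_1,a_2,\dots$ in non-decreasing order of $Y$, and let $X_j=\{a_1,\dots,a_j\}$. For non-decreasing $u$ with $u(\varnothing)=0$, define the measure $m_u(a_j)=u(X_j)-u(X_{j-1})$. Then $I_{m_u}=I_u$. If $u$ is submodular, then $m_u(X)\le u(X)$ for all $X$ (Edmonds [7]). Indeed, for $a_j\in X$ we have $m_u(a_j)\le u(X\cap X_j)-u(X\cap X_{j-1})$.

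Let $\sigma=h+\frac12h^2$, and set $m^0=m_{\Gamma^0}$ and $m^1=m^0+m_\sigma$. Since $-\log(1-h)-\sigma$ is non-decreasing, $m^1\le m_{\Gamma^1}$. Therefore
$$m^i(X)\le\Gamma^i(X)\qquad(X\subseteq A,\ i=0,1).\tag{4.1}$$

Write $U=I_{\Gamma^0}$, $D=I_\sigma$ and $Q=I_{h^2}$, all computed with the current $Y$. The functions $U$, $D$ and $U'$ are convex and vanish at $0$. Since $p\le\frac14$, we have $-\log(1-ph)\le p(\sigma-\frac14h^2)$, whence
$$V\ge z-U(z)-pD(z)+\tfrac14pQ(z)\qquad(z\ge0).\tag{4.2}$$

Taking $z=2$ gives $U(2)\ge1-1/\kappa$, and hence $U'(2)\ge\frac32U(2)\ge1$. There exist therefore $0<z_1\le z_0\le2$ such that
$$U'(z_0)=1,\qquad U'(z_1)+D'(z_1)=1.$$
Thus $\mu^i(a)=m^i(a)f'(z_i-Y(a))$ is a probability measure on $A$. Use (4.1), and bound $f$ below by its tangent at $z_i-Y(a)$, to obtain
$$V^i\le\sup_z\Big\{z-\sum_am^i(a)f(z-Y^i(a))\Big\}\le z_i-I_{m^i}(z_i)+\sum_a\mu^i(a)\big(Y^i(a)-Y(a)\big).$$
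Since $z_0$ maximizes $z-U(z)$, Lemma 4.1(c) yields
$$(1-p)V^0+pV^1\le z_0-U(z_0)-pD(z_1)+p(1-p)\sum_a\big(\mu^0(a)-\mu^1(a)\big)c(a).\tag{4.3}$$

Let $\tau=D'(z_0)$. We need three estimates. First,
$$\mu^0(a)-\mu^1(a)\le m^0(a)\big[f'(z_0-Y(a))-f'(z_1-Y(a))\big].$$
The right side is non-negative, and its sum over $a$ is $D'(z_1)\le\tau$. The sum in (4.3) is therefore at most $w\tau$.

Secondly, the convexity of $U'$ gives $z_1/z_0\ge U'(z_1)\ge1-\tau$. Hence $z_0-z_1\le2\tau$, and $D(z_0)-D(z_1)\le2\tau^2$.

Thirdly, $\sigma\le\frac32h$, so that by the Cauchy–Schwarz inequality
$$\tau^2\le\Big(\frac3\kappa\int_0^{z_0}h(\{Y\le y\})(z_0-y)\,dy\Big)^2\le\frac{18}{\kappa}Q(z_0).$$

Combine these estimates with (4.3), and with (4.2) at $z_0$. Since $\kappa\ge288$,
$$(1-p)V^0+pV^1-V\le p\Big(2\tau^2-\frac{\kappa\tau^2}{72}+w\tau\Big)\le p\Big(w\tau-\frac{\kappa\tau^2}{144}\Big)\le\frac{36pw^2}{\kappa}.$$
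The claim follows because $1-p\ge\frac34$. $\square$

*Proof of Theorem 3.* The quantity $p(1-p)w^2$ is the conditional variance of the next increment of the martingale $M$. The sum of these variances has mean at most $\frac14$. The bound of Lemma 4.2 holds for $\min\{V,1\}$ whatever the value of $V$. The mean of $\min\{V,1\}$ therefore increases by at most $12/\kappa$ during the whole exploration.

Let $\bar y$ be the initial value of $\max_aY(a)$. Initially $\Gamma(A)\ge g$, so
$$V\le\sup_z\{z-gf(z-\bar y)\}=\bar y+\tfrac23\sqrt{\kappa/g}.$$
At the end, if $o\not\to Z$, then $Y=1$ on $A\cap C_o$, while $\Gamma(A\setminus C_o)=0$. In this case $I_\Gamma(1)=0$ and $V\ge1$. Hence
$$\mathbb P(o\not\to Z)-\bar y\le\tfrac23\sqrt{\kappa/g}+12/\kappa\le12g^{-1/3}.$$
The left side equals $\min_a\mathbb P(a\to Z,\ o\not\to Z)$. $\square$

## 5. From one target to the next

We return to $\mathbb Z^d$. It is essential in the next lemma that $\eta$ does not depend on $r$ or $n$.

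**Lemma 5.1.** *Let $q,\epsilon\in(0,1)$. There exists $\eta=\eta(q,\epsilon)\in(0,\epsilon]$, and for all $r,n$ there exists $\rho=\rho(q,\epsilon,r,n)$, with the following property. Let $\mathbb P$ be any product measure on the edges. Let $Q,Z,W\subseteq\mathbb Z^d$, where $Q$ is finite and at distance more than $\rho$ from $o$. Suppose that:*

(i) $\mathbb P(o\to Q\text{ in }W)\ge1-\eta$;

(ii) *for all but at most $n$ vertices $a$ within distance $\rho$ of $Q$, there is an event $E_a$, determined by the edges at $a+B(r)$, such that*
$$\mathbb P(E_a)\ge q,\qquad\mathbb P(E_a,\ a\not\to Z\text{ in }W)\le\tfrac14q\epsilon.$$

*Then $\mathbb P(o\to Z\text{ in }W)\ge1-\epsilon$.*

*Proof.* Choose $\eta\le\epsilon$ such that $12(\log(1/\eta))^{-1/3}<\frac14q\epsilon$. Let $n'=n+4|B(2r)|/(q\epsilon)$ and $\rho=Rn'$. Let $F=\{o\not\to Z\text{ in }W\}$, and suppose that $\mathbb P(F)>\epsilon$.

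Call a vertex $a$ within distance $\rho$ of $Q$ *exceptional* if it has no event $E_a$, or if $\mathbb P(F\cap E_a)<\frac12\mathbb P(F)\mathbb P(E_a)$. By (2.1), a family of vertices of the second type with disjoint boxes $a+B(r)$ has at most $4/(q\epsilon)$ members. There are therefore at most $n'$ exceptional vertices.

Let $A$ be the set of non-exceptional vertices of $W$ within distance $\rho$ of $Q$. A path from $o$ to $Q$ has more than $n'$ vertices within that distance, so $\mathbb P(o\to A\text{ in }W)\ge1-\eta$. For every $a\in A$, however,
$$\mathbb P(F,\ a\to Z\text{ in }W)\ge\tfrac12q\epsilon-\tfrac14q\epsilon.$$
This contradicts Theorem 3 for the graph induced by $W$. $\square$

## 6. Frames and steering

Until the proof of Theorem 1, we assume that $d\ge2$, that $S$ generates $\mathbb Z^d$, that $\mathbf p\in(0,1)^S$, and that $\theta(\mathbf p)>0$. Fix a compact neighbourhood $\mathcal N$ of $\mathbf p$ in $(0,1)^S$. Constants may depend on $S$ and $\mathcal N$.

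Write points of $\mathbb R^d$ as $(y,t)\in\mathbb R^{d-1}\times\mathbb R$. Let $u_1,\dots,u_d$ be unit vectors forming a regular simplex centred at the origin of $\mathbb R^{d-1}$, and let $b_i=(u_i,1)$. Set
$$\iota=\frac1{8d},\qquad K=3d^{d+1},\qquad\iota'=\frac{\iota}{2K}.$$
Fix an $\iota'$-net $\mathcal V$ of the unit sphere of $\mathbb R^d$, with $m$ points say, and let $q=\theta(\mathbf p)/(2m)$.

For an invertible linear map $\phi$ of $\mathbb R^d$, define the events
$$H^i=\Big\{0\to\{x:|\phi x-b_i|\le\iota\}\text{ in }\{x:|\phi x|\le K\}\Big\}.$$
We call $\phi$ a *$(\delta,r)$-frame* for $\mathbf p'$ if there are events $E^1,\dots,E^d$, determined by the edges at $B(r)$, such that
$$\mathbb P_{\mathbf p'}(E^i)>q,\qquad\mathbb P_{\mathbf p'}(E^i\setminus H^i)<\delta.$$
Only finitely many edges are involved, so this is an open condition on $\mathbf p'$.

**Lemma 6.1.** *Let $w<\infty$. Almost surely on $\{0\to\infty\}$, there exists $N$ such that, for every unit vector $u$, we have $0\to\{x:|u\cdot x|\ge w\}$ in $B(N)$.*

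*Proof.* Choose $k$ such that $\max_{s\in S}|u\cdot ks|\ge2w$ for all unit vectors $u$. It suffices to show, for each $s\in S$, that $C_0$ contains two points differing by $ks$.

Suppose that the edges at $B(n)$ join $0$ to a vertex $x\notin B(n)$, the last step being $s_0$. This step moves outwards by at least $1$ in a coordinate in which $x$ lies outside $B(n)$. The path from $x$ with $\lceil kR\rceil$ steps $s_0$ followed by $k$ steps $s$ therefore stays outside $B(n)$. Given the edges at $B(n)$, it is open with probability bounded below uniformly in $n$. Lévy's law completes the proof. $\square$

**Lemma 6.2.** *Let $\delta\in(0,1)$. For all large $r$ and all $\beta>0$, there is a $(\delta,r)$-frame $\phi$ for $\mathbf p$ with $\|\phi\|\le\beta$.*

*Proof.* We vary the shape of an ellipsoid until the likely directions of exit span $\mathbb R^d$.

Let $\Xi$ be the set of configurations $\xi$ at $B(r)$ such that $\mathbb P^\xi(0\to\infty)>1-\delta^m$. By Lévy's law, $\mathbb P(\Xi)>\frac12\theta(\mathbf p)$ for large $r$. Choose $w\ge\max\{R/\iota',K/\beta\}$. By Lemma 6.1, there exists $N$ such that, for each $\xi\in\Xi$,
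$$\mathbb P^\xi\big(0\to\{|u\cdot x|\ge3w\}\text{ in }B(N)\text{ for every unit }u\big)>1-\delta^m.\tag{6.1}$$
Choose $\lambda>4$ such that $N\sqrt d\,e^{-\lambda/2}/w\le\iota'$.

Let $\mathcal K$ be the set of symmetric $d\times d$ matrices $X$ of trace zero whose largest eigenvalue is at most $\lambda$. It is a compact convex neighbourhood of $0$ in the space of such matrices. For $X\in\mathcal K$, let $M_X=e^{-\lambda}e^X/w$, so that $\|M_X\|\le1/w$.

For $v\in\mathcal V$, let $H(X,v)$ be the event that some open path from $0$ first leaves the ellipsoid $\{|M_Xx|<1\}$ at a vertex $x$ with $|M_Xx-v|\le2\iota'$. Every path which leaves the ellipsoid does so in this manner for some $v$, because $R/w\le\iota'$. By the Harris inequality, each $\xi\in\Xi$ has some $v$ with $\mathbb P^\xi(H(X,v))>1-\delta$. Hence there exist $v(X)\in\mathcal V$ and $E(X)\subseteq\Xi$ such that
$$\mathbb P(E(X))>q,\qquad\mathbb P\big(E(X)\setminus H(X,v(X))\big)<\delta.\tag{6.2}$$

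We refine this choice when the largest eigenvalue of $X$ is at least $\lambda-1$. The ellipsoid then lies in a set $\{|u\cdot x|<3w\}$. By (6.1), we may restrict the preceding argument to those $v$ within $2\iota'$ of $M_Xx$ for some $x\in B(N)$. The projection of such a $v$ on the eigenspaces of $X$ with eigenvalues at most $\lambda/2$ has length at most $3\iota'$. All eigenvalues are at least $-(d-1)\lambda$, so
$$v(X)\cdot Xv(X)\ge\tfrac12\lambda(1-9\iota'^2)-9\iota'^2(d-1)\lambda\ge\tfrac14\lambda>1.\tag{6.3}$$

Take finitely many $X_j\in\mathcal K$ and a continuous partition of unity $(\chi_j)$ on $\mathcal K$ such that $\chi_j(X)>0$ implies
$$\|X-X_j\|<1,\qquad\|M_XM_{X_j}^{-1}-I\|<\iota'.\tag{6.4}$$
Write $v_j=v(X_j)$ and
$$\psi(X)=\sum_j\chi_j(X)\,v_jv_j^{\mathsf T}-I/d.$$
This is a continuous field of symmetric matrices of trace zero. By (6.3) and (6.4), $\operatorname{tr}(\psi(X)X)>0$ on $\partial\mathcal K$. The linear homotopy from $\psi$ to the identity map thus has no zero on $\partial\mathcal K$. By the invariance of the Brouwer degree, $\psi(X)=0$ for some $X\in\mathcal K$.

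Fix this $X$. The matrix $\sum_j\chi_j(X)v_jv_j^{\mathsf T}$ has determinant $d^{-d}$. By the Cauchy–Binet formula, there are $d$ indices with $\chi_j(X)>0$, say $1,\dots,d$, such that $|\det(v_1,\dots,v_d)|\ge d^{-d/2}$. The linear map $G$ with $Gv_i=b_i$ has norm at most $\sqrt{2d}\,d^d\le K/2$.

Let $\phi=GM_X$, so that $\|\phi\|\le\beta$. By (6.4), a path realizing $H(X_i,v_i)$ stays in $\{|M_Xx|\le2\}$ and ends where $|M_Xx-v_i|\le4\iota'$. It therefore realizes $H^i$. By (6.2), $\phi$ is a frame with $E^i=E(X_i)$. $\square$

Given a frame $\phi$, we identify a vertex $x$ with the point $\phi x=(y(x),t(x))$, and a subset of $\mathbb R^d$ with the vertices it then contains. Let $L=K+d+15$, and for $|y^*|\le3L$ define the *funnel*
$$F(y^*)=\big\{t\ge-L,\ |y-y^*|\le4L\big\}\setminus\big\{t\ge40dL,\ |y-y^*|>L\big\}.$$

**Lemma 6.3.** *Let $\epsilon\in(0,1)$ and $T<\infty$. There exists $\delta\in(0,q)$, and for each $r$ there exists $\beta>0$, with the following property. Let $\phi$ be a $(\delta,r)$-frame for $\mathbf p'\in\mathcal N$ with $\|\phi\|\le\beta$. Let $o\in B(r)$, and let $\xi$ be a configuration at $B(r)$ such that*
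$$\mathbb P^\xi_{\mathbf p'}\big(o\to\{|\phi x|\ge1\}\big)>1-\delta.\tag{6.5}$$
*Then $\mathbb P^\xi_{\mathbf p'}\big(o\to\{t\ge T\}\text{ in }F(y^*)\big)\ge1-\epsilon$ whenever $|y^*|\le3L$.*

*Proof.* We define a sequence of targets. For $0\le k\le6$, let
$$Q_k=\big\{\zeta=(y,t):\tfrac12\le|\zeta|\le2k+2,\ t\ge\tfrac12k-2\big\}.$$
For $k\ge7$, let
$$Q_k=\big\{\tfrac12k-2\le t\le2k+2,\ |y-y^*|\le\ell_k\big\},\qquad\ell_k=\max\Big\{3L+14-\frac{k-6}{4d},\ d+2\Big\}.$$
Each $Q_k$ has distance at least $\frac12$ from the origin, and its $(K+1)$-neighbourhood lies in $F(y^*)$. Furthermore,
$$\text{if }\operatorname{dist}(\zeta,Q_k)\le\iota,\text{ then }Q_{k+1}\text{ contains the ball of radius }\iota\text{ about some }\zeta+b_i.\tag{6.6}$$
For $k\le5$, this holds because $|b_1-b_2|>\sqrt2$, so that one of $\zeta+b_1$, $\zeta+b_2$ has length at least $1/\sqrt2$. For $k\ge6$, note that every $y$ has some $i$ with $u_i\cdot y\le-|y|/d$, and that then $|y+u_i|\le\max\{|y|-1/(2d),\,d+1\}$. We apply this to $y-y^*$.

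Choose $N$ such that $Q_N\subseteq\{t\ge T\}$. Set $\epsilon_N=\epsilon$ and $\epsilon_k=\eta(q,\epsilon_{k+1})$ for $k<N$, and let $\delta=q\epsilon_0/8$. We write $\mathbb P$ for $\mathbb P_{\mathbf p'}$.

We show next that conditioning on $\xi$ affects few vertices. Let $E_a^i$, $H_a^i$ be the translates of $E^i$, $H^i$ by $a$. Let $\widetilde H_a^i$ be the event that $H_a^i$ occurs without using the edges at $B(r)$. On $H_a^i\setminus\widetilde H_a^i$, closing those edges one at a time produces a configuration in which one of them is pivotal. Hence, for some $C=C(r)$,
$$\mathbb P(H_a^i\setminus\widetilde H_a^i)\le C\sum_{e\text{ at }B(r)}\mathbb P(e\text{ is pivotal for }H_a^i).$$
By translation invariance and (2.2), the squares of the right sides have a sum over $a$ and $i$ which is bounded in terms of $r$ alone. Therefore, for all but at most $n=n(r,\delta)$ vertices $a$,
$$\mathbb P(E_a^i\setminus\widetilde H_a^i)\le2\delta\qquad\text{for all }i.$$
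For such $a$ outside $B(2r)$, the two events are independent of $\xi$, and so
$$\mathbb P^\xi(E_a^i)\ge q,\qquad\mathbb P^\xi(E_a^i\setminus H_a^i)\le2\delta.\tag{6.7}$$

Let $\rho=\max_{k\le N}\rho(q,\epsilon_k,r,n)$, and choose $\beta$ such that $\beta(\rho+R+2r\sqrt d)\le\iota$. We claim that
$$\mathbb P^\xi\big(o\to Q_k\text{ in }F(y^*)\big)\ge1-\epsilon_k\qquad(0\le k\le N).$$
For $k=0$ this follows from (6.5). For the inductive step, apply Lemma 5.1 with $Q=Q_k$, $Z=Q_{k+1}$ and $W=F(y^*)$. By the choice of $\beta$, the lattice distance from $o$ to $Q_k$ exceeds $\rho$. Moreover, any $a$ within lattice distance $\rho$ of $Q_k$ lies outside $B(2r)$ and satisfies $\operatorname{dist}(\phi a,Q_k)\le\iota$. Hypothesis (ii) now follows from (6.6) and (6.7). The case $k=N$ is the lemma. $\square$

## 7. The block construction, and proof of Theorem 1

Let $0<\epsilon<\frac18$. We choose the parameters in the following order.

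1. Let $\eta=\eta(q,\epsilon^2)$, choose $J$ such that $(1-\eta)^J\le\epsilon$, and set $T=2LJ+40dL+2$.
2. Take $\delta$ from Lemma 6.3, with $q\epsilon^2/4$ and $2T$ in place of $\epsilon$ and $T$.
3. Let $E$ be the set of configurations $\xi$ at $B(r)$ with $\mathbb P_{\mathbf p}^\xi(0\to\infty)>1-\delta$. Take $r$ so large that Lemma 6.2 applies and $\mathbb P_{\mathbf p}(E)>(1-\epsilon)\theta(\mathbf p)$.
4. Let $\rho=\rho(q,\epsilon^2,r,0)$. Take $\beta$ from Lemma 6.3, reduced so that $\beta(\rho+R+r\sqrt d)\le1$. Take a $(\delta,r)$-frame $\phi$ for $\mathbf p$ with $\|\phi\|\le\beta$.

For all $\mathbf p'$ in some neighbourhood $\mathcal N'\subseteq\mathcal N$ of $\mathbf p$, the map $\phi$ remains a frame, $\mathbb P_{\mathbf p'}(E)>(1-\epsilon)\theta(\mathbf p)>q$, and (6.5) holds with $o=0$ for every $\xi\in E$. Indeed, these are finitely many strict inequalities concerning finitely many edges. Fix $\mathbf p'\in\mathcal N'$ and write $\mathbb P=\mathbb P_{\mathbf p'}$.

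Let $e_1$ be the first basis vector of $\mathbb R^{d-1}$. For $i\in\mathbb Z$, define the tubes
$$\mathcal T_i=\{t\ge-L,\ |y-iLe_1|\le L\},\qquad\mathcal T_i^+=\{t\ge-L,\ |y-iLe_1|\le5L\}.$$
Let $\Sigma=\bigcup_i\mathcal T_i^+$ and $\Sigma_n=\Sigma\cap\{t<nT\}$. Let $\mathcal F_s$ be generated by the edges at $\{t<s\}$. Conditional probabilities are defined by integrating over the remaining edges.

Fix $o\in B(r)$. For $n\ge1$, call $(i,n)$ *good* if
$$\mathbb P\big(o\to\{t\ge(n+1)T\}\text{ in }\Sigma_n\cup\mathcal T_i\ \big|\ \mathcal F_{nT}\big)\ge1-\epsilon.$$
Observe that
$$\text{if }(i,n)\text{ is good, the edges at }\Sigma_n\text{ join }o\text{ to }\mathcal T_i\cap\{nT\le t\le nT+1\}.\tag{7.1}$$

**Lemma 7.1.** *There are events $G_{i,n}$, determined by the edges at $\Sigma_n\cup(\mathcal T_i^+\cap\Sigma_{n+1})$, such that:*

(a) *on $G_{i,n}$, both $(i-1,n+1)$ and $(i+1,n+1)$ are good;*

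(b) *if $(i,n)$ is good, then $\mathbb P(G_{i,n}\mid\mathcal F_{nT})\ge1-4\epsilon$.*

*Proof.* Let
$$W^\pm=\Sigma_n\cup(\mathcal T_i^+\cap\Sigma_{n+1})\cup\mathcal T_{i\pm1},\qquad H^\pm=\big\{o\to\{t\ge(n+2)T\}\text{ in }W^\pm\big\}.$$
Define $G_{i,n}$ to be the event that $\mathbb P(H^\pm\mid\mathcal F_{(n+1)T})\ge1-\epsilon$ for both signs. It depends only on the stated edges, and (a) holds since $W^\pm\subseteq\Sigma_{n+1}\cup\mathcal T_{i\pm1}$.

For (b), condition on $\mathcal F_{nT}$ and suppose that $(i,n)$ is good. For $0\le j\le J$, let $s_j=nT+2Lj$ and
$$D_j=\big\{o\to\{t\ge s_j\}\text{ in }\Sigma_n\cup\mathcal T_i\big\}.$$
These events decrease with $j$, and $D_j\in\mathcal F_{s_j}$. Let $\nu$ be the first $j<J$ such that $\mathbb P(D_{j+1}\mid\mathcal F_{s_j})\ge1-\eta$, with $\nu=\infty$ if there is none. By successive conditioning, $D_J\cap\{\nu=\infty\}$ has probability at most $(1-\eta)^J\le\epsilon$. Since $D_J$ has probability at least $1-\epsilon$, we have $\nu<\infty$ with probability at least $1-2\epsilon$.

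Suppose that $\nu=j$. We apply Lemma 5.1 to $\mathbb P(\cdot\mid\mathcal F_{s_j})$, with $\epsilon^2$ in place of $\epsilon$, and with
$$Q=\mathcal T_i\cap\{s_{j+1}\le t\le s_{j+1}+1\},\qquad Z=\{t\ge(n+2)T\},\qquad W=W^\pm.$$
The lattice distance from $o$ to $Q$ exceeds $\rho$, and hypothesis (i) holds by the definition of $\nu$.

Let $a$ be within lattice distance $\rho$ of $Q$, and let $y^*=(i\pm1)Le_1-y(a)$, so that $|y^*|\le3L$. The translated funnel $\phi a+F(y^*)$ lies in $W^\pm$. Both it and $a+B(r)$ lie in $\{t\ge s_j\}$, where the conditioning has no effect. By Lemma 6.3, hypothesis (ii) holds with $E_a$ the translate of $E$ by $a$.

Thus $\mathbb P(H^\pm\mid\mathcal F_{s_j})\ge1-\epsilon^2$. By Markov's inequality, $\mathbb P(G_{i,n}\mid\mathcal F_{s_j})\ge1-2\epsilon$ on $\{\nu=j\}$, and (b) follows. $\square$

Given $\mathcal F_{nT}$, the events $G_{i,n}$, $i\in\mathbb Z$, are $10$-dependent. By [16], a $10$-dependent family of events with probabilities at least $1-8\epsilon$ dominates an independent family of density $\pi(\epsilon)$, where $\pi(\epsilon)\to1$ as $\epsilon\to0$. Applying this in each generation, we find that the good pairs dominate directed site percolation on $\mathbb Z^2$ of density $\pi(\epsilon)$. The cluster of a given site in that process is infinite with probability $1-\gamma(\epsilon)$, where $\gamma(\epsilon)\to0$ (see [10]). Therefore, if $(0,1)$ is good,
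$$\mathbb P(\text{every generation contains a good pair}\mid\mathcal F_T)\ge1-\gamma(\epsilon).\tag{7.2}$$

To start the process, suppose that $o$ and $\xi$ satisfy (6.5). Lemma 6.3 with $y^*=0$, followed by Markov's inequality, gives
$$\mathbb P^\xi\big((0,1)\text{ is good}\big)\ge1-\epsilon.\tag{7.3}$$
Take $o=0$ and $\xi\in E$. By (7.1)–(7.3),
$$\mathbb P_{\mathbf p'}(0\to\infty\text{ in }\Sigma)\ge(1-\epsilon)^2(1-\gamma(\epsilon))\,\theta(\mathbf p)\qquad(\mathbf p'\in\mathcal N').\tag{7.4}$$

*Proof of Theorem 1.* As a decreasing limit of polynomials, $\theta$ is upper semicontinuous. It remains to prove lower semicontinuity at each $\mathbf p$ with $\theta(\mathbf p)>0$.

By monotonicity, we may discard the steps $s$ with $p_s=0$. We may then replace $\mathbb Z^d$ by the group generated by the remaining steps. This group has rank at least $2$. Indeed, in rank $1$ there are almost surely arbitrarily long intervals, on both sides of the origin, at which all edges are closed.

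The assumptions of Section 6 now hold. Since $\epsilon$ is arbitrary, (7.4) gives $\liminf_{\mathbf p'\to\mathbf p}\theta(\mathbf p')\ge\theta(\mathbf p)$. $\square$

## 8. Proof of Theorem 2

Discard the steps with $p_s=0$, and take $\mathbf p'=\mathbf p$ and $\epsilon$ small in Section 7. The set $\Sigma$ lies within bounded distance of a two-dimensional subspace, so part (b) follows from (7.4).

For part (a), fix $x$ and $x'$. Let $I$ be the event that both are joined to infinity, and let $U$ be the event that a vertex $z$ exists as stated. Let $E'$ be the set of configurations $\xi$ at $B(r)$ with $\mathbb P^\xi(I)>1-\delta$. In step 3, take $r$ so large that, in addition, $x,x'\in B(r)$ and $\mathbb P(I\setminus E')\le\epsilon$. This is possible by Lévy's law.

Call a pair *doubly good* if it is good for both $o=x$ and $o=x'$. For $\xi\in E'$, both vertices satisfy (6.5). The intersection of the two events given by Lemma 7.1 has conditional probability at least $1-8\epsilon$ at a doubly good pair, so (7.2) applies to such pairs. Let $I'$ be the event that every generation contains a doubly good pair. By (7.2) and (7.3),
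$$\mathbb P(I\setminus I')\le3\epsilon+\gamma(\epsilon).\tag{8.1}$$

Suppose that $(i,n)$ is doubly good. By (7.1), the edges at $\Sigma_n$ join $x$ and $x'$ to vertices $v$ and $v'$ of $\mathcal T_i\cap\{nT\le t\le nT+1\}$. The difference $v-v'$ belongs to a finite set which does not depend on $i$ or $n$. Since $S$ generates $\mathb Z^d$, there are directed lattice paths of bounded length from $v$ and $v'$ to a common vertex.

Some $s\in S$ has $t(s)>0$, because $H^1$ has positive probability. Prefix both paths with the same large fixed number of steps $s$. We obtain paths of bounded length, lying in $\{t\ge nT\}$, from $v$ and $v'$ to a vertex $z$ with $t(z)\ge nT+L$.

By (7.4) and translation invariance, $z\to\infty$ in $\{t\ge nT\}$ with probability bounded away from zero. By the Harris inequality, there is therefore a constant $c>0$ such that, on $I'$,
$$\mathbb P(U\mid\mathcal F_{nT})\ge c\qquad\text{for all }n.$$
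Lévy's law implies that $U$ occurs almost surely on $I'$. By (8.1), $\mathbb P(I\setminus U)\le3\epsilon+\gamma(\epsilon)$, and we let $\epsilon\to0$. $\square$
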